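\documentclass[12pt]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\onabla}{\overline{\nabla}}
\newcommand{\kmax}{\kappa_{\max}}

\title[The asymptotic Plateau problem]{A short proof of existence for hypersurfaces of constant higher order mean curvature in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that a smooth mean-convex boundary at infinity of hyperbolic space is spanned by a complete admissible graph with $H_k^{1/k}=\sigma$, for every $k$ and every $\sigma\in(0,1)$. The curvature estimate is localized to the caps which totally geodesic hemispheres cut from the graph. No concavity inequality special to $H_k$ is used, and the proof applies to the whole class of curvature functions considered by Guan and Spruck.
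\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $n\ge2$, and let $\Gamma\subset\bR^n$ be an open symmetric convex cone with vertex at the origin which contains the positive cone $\Gamma^+$. We consider symmetric functions $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ satisfying the conditions of Guan and Spruck \cite{JEMS}:
\begin{gather}
f_i:=\frac{\partial f}{\partial\kappa_i}>0\ \text{ in }\Gamma,\qquad f\text{ is concave in }\Gamma,\label{f1}\\
f>0\ \text{ in }\Gamma,\qquad f=0\ \text{ on }\partial\Gamma,\label{f2}\\
f\text{ is homogeneous of degree one},\qquad f(1,\dots,1)=1,\label{f3}
\end{gather}
and, for some $\varepsilon_0>0$ and uniformly for $\kappa$ in a neighborhood of $(1,\dots,1)$,
\begin{equation}\label{f4}
\lim_{t\to\infty}f(\kappa_1,\dots,\kappa_{n-1},\kappa_n+t)\ge1+\varepsilon_0 .
\end{equation}
For $\sigma\in(0,1)$ and a closed hypersurface $\Lambda$ of the ideal boundary $\partial_\infty\bH^{n+1}$, the asymptotic Plateau problem asks for a complete hypersurface $\Sigma\subset\bH^{n+1}$, with principal curvatures $\kappa[\Sigma]$, such that
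\begin{equation}\label{problem}
f(\kappa[\Sigma])=\sigma,\qquad\kappa[\Sigma]\in\Gamma,\qquad\partial_\infty\Sigma=\Lambda .
\end{equation}
The main example is the $k$-th order mean curvature on the G\r{a}rding cone,
\[
f=H_k^{1/k},\qquad\Gamma=\Gamma_k=\{H_1>0,\dots,H_k>0\},\qquad1\le k\le n,
\]
where $H_k$ is the normalized $k$-th elementary symmetric polynomial. It satisfies \eqref{f1}--\eqref{f4}, as do the quotients $(H_k/H_l)^{1/(k-l)}$, $1\le l<k$, on $\Gamma_k$; see \cite{CNS,JEMS}.

The problem goes back to Anderson's work \cite{Anderson} on minimal varieties. Constant mean curvature was treated in \cite{NS,AJM}, among other places, and constant Gauss curvature in \cite{RS}. The locally convex case $\Gamma=\Gamma^+$ was settled by Guan, Spruck, Szapiel and Xiao \cite{JGA,SGAR,JDG}. For a general cone and mean-convex $\Lambda$, Guan and Spruck \cite{JEMS} solved \eqref{problem} when $\sigma>\sigma_0\approx0.37$, and they expected the result to hold for all $\sigma\in(0,1)$. Xiao \cite{Xiao} reduced $\sigma_0$ to about $0.146$.

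The full range of $\sigma$ has since been reached for particular functions $f$. For $H_k^{1/k}$, Lu \cite{Lu} treated $k=n-1$, and Wang treated $k=2$ and $k=n-2$; see \cite{Wang-II} and the account in \cite{Wang}. Wang \cite[Theorem 1.1]{Wang} then proved existence whenever $2k/n>(3-\sqrt5)/2$. At the same time Mei and Yan \cite{MY} obtained all $2\le k\le n-1$, a range which is also recovered in the appendix of \cite{Wang}. The quotients $H_k/H_{k-1}$ are treated in \cite{Wang-I}, and the geometric means of $p$-fold sums of curvatures in \cite{ShiSui}.

The purpose of this note is to give a simpler proof of the theorems of Wang and Mei--Yan. The proof does not use the form of $f$, so we state the result in general.

\begin{theorem}\label{main}
Let $f$ satisfy \eqref{f1}--\eqref{f4}; for instance, let $f=H_k^{1/k}$ and $\Gamma=\Gamma_k$ with any $1\le k\le n$. Let $0<\sigma<1$. In the upper half-space model, let $\Lambda=\partial\Omega$, where $\Omega\subset\bR^n$ is a smooth bounded domain whose boundary has non-negative Euclidean mean curvature for the inward normal. Then \eqref{problem} has a smooth complete solution $\Sigma$. It is the graph of a function $u\in C^\infty(\Omega)\cap C^1(\overline\Omega)$, and its principal curvatures are bounded.
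\end{theorem}

\begin{remark}
Theorem \ref{main} contains \cite[Theorem 1.1]{Wang} and \cite[Theorem 1.1]{MY}. It also removes the restriction $\sigma>\sigma_0$ from the existence statement of \cite{JEMS}.
\end{remark}

Like the earlier proofs, ours starts from the approximate Dirichlet problem
\begin{equation}\label{approx}
f(\kappa[\operatorname{graph}u])=\sigma\quad\text{in }\Omega,\qquad u=\varepsilon\quad\text{on }\partial\Omega,
\end{equation}
which Guan and Spruck solved for all $\sigma\in(0,1)$ and small $\varepsilon>0$. The difficulty is to bound the largest principal curvature $\kmax$ independently of $\varepsilon$.

In \cite{Lu,Wang,MY} this is done by applying the maximum principle on the whole graph to $\kmax/(\nu^{n+1})^N$, where $\nu$ is the Euclidean unit normal and $N>1$. This leaves a negative third order term, which is controlled by a refined concavity inequality for $H_k$. Both \cite{Wang} and \cite{MY} depend on the recent inequality of Yan \cite{Yan}, and \cite{Wang} uses a second inequality for semi-convex curvature vectors. One could avoid all this if a large multiple of $\sum f_i$ were available. Negative powers of the height $u$ produce such a term, but they make the estimate depend on $\varepsilon$; compare \cite[Section 3.1]{Wang}.

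We obtain the term $\sum f_i$ from a different factor. For a ball $B_R(p)\subset\Omega$, put
\begin{equation}\label{eta}
\eta=\frac{R^2-|x-p|^2-x_{n+1}^2}{2Rx_{n+1}} .
\end{equation}
This function vanishes on the totally geodesic hemisphere over the ball. It satisfies the same Hessian equation as $1/x_{n+1}$, so it produces the same good term. Unlike $1/x_{n+1}$, it is bounded above on the graph in terms of $\sigma$ alone. It is therefore a cutoff for a Pogorelov type estimate which does not involve $\varepsilon$. The hemispheres meet $\bR^n$ vertically while the graph has bounded slope, so the caps which they cut off cover the graph near $\partial\Omega$, apart from a strip of width $\varepsilon$. Away from $\partial\Omega$ the height is bounded below, and there a negative power of $u$ costs nothing. A single computation handles both regions.

That computation is an adaptation of the interior estimate of Sheng, Urbas and Wang \cite{SUW} for Euclidean graphs with affine boundary values. In $\bH^{n+1}$, the closest earlier work is that of Sui and Sun \cite{SuiSun}. They proved a Pogorelov type estimate for prescribed $k$-curvature, with a cutoff built from a solution of the homogeneous equation spanning $\Lambda$. For $k<n$ they deduced existence when $\Omega$ is a ball, in which case that solution is a hemisphere. The weight $\nu^{n+1}-a$ used below and the identities behind it come from \cite{JGA,JEMS,SGAR}, and \cite{JDG} combines this weight with a power of $u$ in the convex case. Our contribution is the observation that hemispheres over \emph{interior} balls give a scale-invariant estimate, and that this suffices for every mean-convex $\Omega$.

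Section \ref{prelim} collects standard formulas and states the result of Guan and Spruck on \eqref{approx}. The curvature estimate is proved in Section \ref{estimate}, and Theorem \ref{main} is deduced in Section \ref{limit}.

\section{Preliminaries}\label{prelim}

\subsection{The upper half-space model}

We write $\bH^{n+1}=\{X=(x,x_{n+1}):x_{n+1}>0\}$, with metric $\bar g=x_{n+1}^{-2}|dX|^2$ and connection $\onabla$. The graph $\Sigma$ of a positive function $u$ has upward Euclidean and hyperbolic unit normals
\[
\nu=\frac{(-Du,1)}{\sqrt{1+|Du|^2}},\qquad\bn=u\nu .
\]
In a local orthonormal frame $e_1,\dots,e_n$ for the induced hyperbolic metric, the second fundamental form is $h_{ij}=\bar g(\onabla_{e_i}e_j,\bn)$. We denote covariant derivatives on $\Sigma$ by subscripts, so that $h_{ijk}=\nabla_kh_{ij}$ and $h_{ijkl}=\nabla_l\nabla_kh_{ij}$. The tensor $h_{ijk}$ is symmetric by the Codazzi equation. At a point where $h_{ij}=\kappa_i\delta_{ij}$, the Gauss equation gives
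\begin{equation}\label{commute}
h_{11ii}=h_{ii11}+(\kappa_1\kappa_i-1)(\kappa_1-\kappa_i).
\end{equation}

\begin{definition}
A function $\ell$ on $\bH^{n+1}$ is \emph{linear} if $\onabla^2\ell=\ell\,\bar g$.
\end{definition}

The coordinate functions of the hyperboloid model are linear. In the half-space model their span is that of $1/x_{n+1}$, $x_i/x_{n+1}$ $(1\le i\le n)$ and $|X|^2/x_{n+1}$. In particular $1/x_{n+1}$ and the function $\eta$ in \eqref{eta} are linear. Direct differentiation gives the hyperbolic lengths of their gradients:
\begin{equation}\label{gradients}
\Big|\onabla\frac1{x_{n+1}}\Big|=\frac1{x_{n+1}},\qquad
|\onabla\eta|^2=\frac{|x-p|^2}{R^2}+\Big(\frac{x_{n+1}}R+\eta\Big)^2=1+\eta^2 .
\end{equation}

\subsection{Properties of the curvature function}

Let $\kappa\in\Gamma$ with $f(\kappa)=\sigma$ and $\kappa_1\ge\dots\ge\kappa_n$. Symmetry, \eqref{f1} and \eqref{f3} imply
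\begin{equation}\label{basic}
0<f_1\le\dots\le f_n,\qquad\sum f_i\kappa_i=\sigma,\qquad\sum f_i\ge1,\qquad\sum\kappa_i\ge n\sigma .
\end{equation}
The last two inequalities hold because $f$ lies below its tangent planes at $\kappa$ and at $(1,\dots,1)$. The last one gives
\begin{equation}\label{kappa}
\kappa_1\ge\sigma,\qquad|\kappa_i|\le(n-1)\kappa_1 .
\end{equation}

Let $F(A)=f(\lambda(A))$ for symmetric matrices $A$ with eigenvalues $\lambda(A)\in\Gamma$, and let $F^{ij}$, $F^{ij,rs}$ be the derivatives of $F$. At $A=\operatorname{diag}(\kappa)$ we have $F^{ij}=f_i\delta_{ij}$, and for symmetric $B$ we have the standard formula \cite{Andrews,Gerhardt}
\[
\sum F^{ij,rs}B_{ij}B_{rs}=\sum_{i,j}f_{ij}B_{ii}B_{jj}+\sum_{i\ne j}\frac{f_i-f_j}{\kappa_i-\kappa_j}B_{ij}^2 .
\]
Here the quotients are read as limits when $\kappa_i=\kappa_j$. By concavity, the first sum on the right and each term of the second are non-positive. Hence
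\begin{equation}\label{AG}
-\sum F^{ij,rs}B_{ij}B_{rs}\ge2\sum_{\kappa_i<\kappa_1}\frac{f_i-f_1}{\kappa_1-\kappa_i}B_{1i}^2 .
\end{equation}

\subsection{The equation and its linearization}

The principal curvatures of the graph of $u$ are the eigenvalues of
\begin{equation}\label{matrix}
A[u]=\nu^{n+1}\big(I+u\,\gamma\,D^2u\,\gamma\big),\qquad\gamma=(I+Du\otimes Du)^{-1/2};
\end{equation}
see \cite[Section 2]{JEMS}. A positive function $u$ is \emph{admissible} if they lie in $\Gamma$ at every point. For such $u$ the equation $F(A[u])=\sigma$ is elliptic, and it is concave in $D^2u$. We quote the following result, which is also the starting point of \cite{Wang,MY}.

\begin{theorem}[{Guan--Spruck \cite[Theorem 1.3 and Proposition 4.1]{JEMS}}]\label{GS}
Let $f$, $\Omega$ and $\sigma\in(0,1)$ be as in Theorem \ref{main}. For every sufficiently small $\varepsilon>0$, problem \eqref{approx} has an admissible solution $u\in C^\infty(\overline\Omega)$. It satisfies
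\begin{equation}\label{slope}
\nu^{n+1}\ge\sigma,\qquad\text{that is,}\qquad|Du|\le\tau:=\frac{\sqrt{1-\sigma^2}}{\sigma}.
\end{equation}
\end{theorem}

On the graph $\Sigma$ of this solution we write
\[
\cL=\sum F^{ij}\nabla_i\nabla_j,\qquad T=\sum f_i,\qquad S=\sum f_i\kappa_i^2,
\]
and
\[
\phi=\frac{\nu^{n+1}-a}{u},\qquad a=\frac\sigma2 .
\]
By \eqref{slope}, $a\le u\phi\le1$. The next lemma is essentially contained in \cite{SGAR}; see also \cite[Section 2]{JDG}.

\begin{lemma}\label{identities}
Let $\ell$ be linear and let $\ell_\bn=\bar g(\onabla\ell,\bn)$. At a point of $\Sigma$ where $h_{ij}=\kappa_i\delta_{ij}$,
\begin{gather}
\cL\ell=T\ell+\sigma\ell_\bn,\label{Lell}\\
\frac{|\phi_i|}{\phi}\le\frac na\,\kmax,\qquad-\frac{\cL\phi}{\phi}\ge(1+a)S-3.\label{Lphi}
\end{gather}
\end{lemma}

\begin{proof}
Since $\onabla^2\ell=\ell\bar g$, the Gauss and Weingarten formulas give
\[
\ell_{ij}=\ell\,\delta_{ij}+\ell_\bn h_{ij},\qquad(\ell_\bn)_i=-\sum_jh_{ij}\ell_j .
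\]
The first identity yields \eqref{Lell}. Differentiating the second, and using the Codazzi equation and the differentiated equation $\sum_if_ih_{iij}=0$, we get
\[
\cL\ell_\bn=-\sigma\ell-S\ell_\bn .
\]
Now take $\ell=1/x_{n+1}$. Then $\ell_\bn=-\nu^{n+1}/u$ and $\phi=-\ell_\bn-a\ell$. Thus $\phi_i=(\kappa_i-a)\ell_i$. Here $|\ell_i|\le1/u\le\phi/a$, and $|\kappa_i-a|\le n\kmax$ by \eqref{kappa}. This proves the first part of \eqref{Lphi}. For the second,
\[
-\frac{\cL\phi}{\phi}=\frac{\nu^{n+1}S+aT-\sigma(1+a\nu^{n+1})}{\nu^{n+1}-a}\ge(1+a)S-3,
\]
because $\sigma/2\le\nu^{n+1}-a\le1$ and $a\nu^{n+1}\le1/2$.
\end{proof}

\section{The curvature estimate}\label{estimate}

Throughout this section, $u$ is the solution in Theorem \ref{GS}, $\Sigma$ is its graph, and $d(x)=\operatorname{dist}(x,\partial\Omega)$ is the Euclidean distance to the boundary.

\begin{theorem}\label{curvature}
There is a constant $C=C(n,\sigma,\Omega)$ such that, for all sufficiently small $\varepsilon$,
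\[
\kmax\le C\qquad\text{on }\{x\in\Omega:d(x)\ge\varepsilon\}.
\]
\end{theorem}

We first carry out the maximum principle computation with a linear function as a weight. We then apply it with $\eta$ near $\partial\Omega$ and with $1/x_{n+1}$ elsewhere.

\subsection{The test function}

For a linear function $\ell$, consider on $\Sigma$
\[
Q_\ell=\frac{\ell^4\kmax}{\phi}=\frac{\ell^4\,u\,\kmax}{\nu^{n+1}-a}.
\]

\begin{lemma}\label{key}
Suppose that $Q_\ell$ has a local maximum at an interior point $X_0\in\Sigma$ at which $0<\ell\le|\onabla\ell|$. Then
\[
\kmax\le C_0\,\frac{|\onabla\ell|}{\ell}\qquad\text{at }X_0,
\]
where $C_0$ depends only on $n$ and $\sigma$.
\end{lemma}

\begin{proof}
Choose an orthonormal basis at $X_0$ in which $h_{ij}=\kappa_i\delta_{ij}$ and $\kappa_1\ge\dots\ge\kappa_n$. Extend it by parallel transport along the geodesics of $\Sigma$ issuing from $X_0$. We have $h_{11}\le\kmax$ with equality at $X_0$. So, whatever the multiplicity of $\kappa_1$, the smooth function
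\[
\log h_{11}-\log\phi+4\log\ell
\]
has a local maximum at $X_0$. From now on everything is evaluated at $X_0$. Put
\[
M=\frac{|\onabla\ell|}{\ell}\ge1,\qquad b_i=\frac{h_{11i}}{\kappa_1},\qquad y_i=\frac{\phi_i}{\phi},\qquad z_i=\frac{\ell_i}{\ell}.
\]
We may assume that $\kappa_1\ge M$. The first and second derivative tests give
\begin{equation}\label{first}
b_i-y_i+4z_i=0
\end{equation}
and
\begin{equation}\label{second}
0\ge\frac1{\kappa_1}\sum f_ih_{11ii}-\frac{\cL\phi}{\phi}+4\frac{\cL\ell}{\ell}+\sum f_iE_i,
\end{equation}
where $E_i=y_i^2-b_i^2-4z_i^2$.

Define
\[
\mu_i=\begin{cases}f_i-f_1&\text{if }\kappa_i\ge-\kappa_1/2,\\[2pt]0&\text{if }\kappa_i<-\kappa_1/2.\end{cases}
\]
In the first case $(f_i-\mu_i)\kappa_1^2=f_1\kappa_1^2$, and in the second $(f_i-\mu_i)\kappa_1^2\le4f_i\kappa_i^2$. So for every $i$,
\begin{equation}\label{mu}
\mu_i\ge0,\qquad0<f_i-\mu_i\le\frac{4S}{\kappa_1^2}.
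\end{equation}
Differentiate $F(h_{ij})=\sigma$ twice in the direction $e_1$, and apply \eqref{AG} with $B_{ij}=h_{ij1}$. Since $B_{1i}=\kappa_1b_i$, and since $\mu_i=0$ when $\kappa_i=\kappa_1$, we find
\[
\frac1{\kappa_1}\sum f_ih_{ii11}\ge\sum_{\kappa_i<\kappa_1}\frac{2\kappa_1}{\kappa_1-\kappa_i}(f_i-f_1)b_i^2\ge\frac43\sum\mu_ib_i^2 .
\]
By \eqref{commute} and \eqref{basic} it follows that
\[
\frac1{\kappa_1}\sum f_ih_{11ii}\ge\sigma\kappa_1-S-T+\frac43\sum\mu_ib_i^2 .
\]
We insert this in \eqref{second}, together with \eqref{Lphi} and the bound $\cL\ell/\ell\ge T-M$ from \eqref{Lell}. The multiples of $T$ add up to $3T>0$, which we discard. As $M\ge1$, we obtain
\begin{equation}\label{third}
0\ge\sigma\kappa_1-7M+aS+\sum\Big(\frac43\mu_ib_i^2+f_iE_i\Big).
\end{equation}

It remains to bound the last sum. Using \eqref{first} to eliminate $y_i$ from $E_i$, we get
\[
\frac43b_i^2+E_i=\frac43b_i^2+8b_iz_i+12z_i^2=\frac43(b_i+3z_i)^2\ge0 .
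\]
Eliminating $b_i$ instead, and using $|y_i|\le n\kappa_1/a$ and $|z_i|\le M\le\kappa_1$, we get
\[
E_i=8y_iz_i-20z_i^2\ge-C_1M\kappa_1,\qquad C_1=\frac{8n}{a}+20 .
\]
These two inequalities and \eqref{mu} give, for each $i$,
\[
\frac43\mu_ib_i^2+f_iE_i=\mu_i\Big(\frac43b_i^2+E_i\Big)+(f_i-\mu_i)E_i\ge-\frac{4C_1M}{\kappa_1}\,S .
\]
Thus \eqref{third} implies
\[
0\ge(\sigma\kappa_1-7M)+\Big(a-\frac{4nC_1M}{\kappa_1}\Big)S .
\]
The two brackets cannot both be positive, so $\kappa_1\le\max\{7/\sigma,\,4nC_1/a\}\,M$.
\end{proof}

\subsection{The estimate under a hemisphere}

The first inequality in the next lemma is a form of the equidistant sphere barrier of \cite[Section 3]{JEMS}. The second is the Pogorelov type estimate.

\begin{lemma}\label{cap}
Let $B_R(p)\subset\Omega$ be an open ball and let $\eta$ be given by \eqref{eta}. Then
\begin{alignat}{2}
\eta&\le1/\tau&\qquad&\text{on }\Sigma,\label{cap1}\\
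\eta^4\,u\,\kmax&\le C(n,\sigma)\,R&&\text{on }\Sigma\cap\{\eta\ge0\}.\label{cap2}
\end{alignat}
\end{lemma}

\begin{proof}
We may assume that $\eta>0$ somewhere on $\Sigma$. On the cap $\Sigma\cap\{\eta\ge0\}$ we have $|x-p|^2+u^2\le R^2$. Since $u>0$ on $\overline\Omega$, the cap is a compact subset of the interior of $\Sigma$, and $u\le R$ on it.

At a maximum point of $\eta$ on the cap, \eqref{Lell}, \eqref{gradients} and $T\ge1$ give
\[
0\ge\cL\eta\ge\eta-\sigma\sqrt{1+\eta^2}.
\]
Hence $\eta\le\sigma/\sqrt{1-\sigma^2}$, which is \eqref{cap1}.

The maximum of $Q_\eta$ on the cap is attained at a point where $\eta>0$. By \eqref{gradients}, Lemma \ref{key} applies at that point, and there
\[
Q_\eta\le\frac Ra\,\eta^4\kmax\le\frac{C_0R}{a}\,\eta^3\sqrt{1+\eta^2}\le C(n,\sigma)R
\]
by \eqref{cap1}. Since $\eta^4u\kmax\le Q_\eta$, this proves \eqref{cap2}.
\end{proof}

\subsection{The proof concluded}

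Fix $r>0$ so small that $\Omega$ has an interior tangent ball of radius $r$ at each boundary point and that $d$ is smooth on $\{x\in\overline\Omega:d\le r\}$. Let $x\in\Omega$ and $d=d(x)$, and suppose that either $R=d$ or $d\le R\le r$. Then there is a ball $B_R(p)\subset\Omega$ with $|x-p|=R-d$. In the first case we take $p=x$. In the second we take the interior ball of radius $R$ tangent to $\partial\Omega$ at the point nearest to $x$. For this ball, \eqref{eta} and \eqref{cap1} give
\begin{equation}\label{etax}
\eta(x,u(x))=\frac du-\frac{d^2+u^2}{2Ru}\le\frac1\tau .
\end{equation}
With $R=d$ this reads $u^2+2du/\tau\ge d^2$. Solving for $u$, and using \eqref{slope} for the upper bound, we obtain
\begin{equation}\label{height}
c\,d\le u\le\varepsilon+\tau d\quad\text{in }\Omega,\qquad c=\sqrt{\frac{1-\sigma}{1+\sigma}} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{curvature}]
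Put $K=1+(1+\tau)^2$ and $\delta=r/K$, and let $\varepsilon\le\delta$. Where $d\ge\varepsilon$, \eqref{height} gives $u\le(1+\tau)d$, and hence $d^2+u^2\le Kd^2$.

Suppose first that $\varepsilon\le d(x)\le\delta$. Taking $R=Kd$ in \eqref{etax}, we have
\[
\eta(x,u(x))\ge\frac d{2u}\ge\frac1{2(1+\tau)} .
\]
Also $R/u\le K/c$ by \eqref{height}. Therefore \eqref{cap2} yields
\begin{equation}\label{collar}
\kmax\le C(n,\sigma)\qquad\text{on }\{\varepsilon\le d\le\delta\}.
\end{equation}

On the compact set $\{x\in\Omega:d\ge\delta\}$ we have $c\delta\le u\le(1+\tau)\operatorname{diam}\Omega$. Take $\ell=1/x_{n+1}$. On this set $Q_\ell/\kmax$ then lies between two positive constants which depend only on $\sigma$ and $\Omega$. Consider a point where $Q_\ell$ attains its maximum over the set. If $d=\delta$ at that point, then $\kmax$ is bounded there by \eqref{collar}. If $d>\delta$, then $\kmax\le C_0$ there by Lemma \ref{key} and \eqref{gradients}. In both cases $Q_\ell$, and hence $\kmax$, is at most $C(n,\sigma,\Omega)$ on $\{d\ge\delta\}$.
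\end{proof}

\begin{remark}
The strip $\{d<\varepsilon\}$ disappears in the limit, so no estimate is needed there. One is nevertheless available. On the strip $\varepsilon\le u\le(1+\tau)\varepsilon$, the lower bound being \cite[Lemma 3.1]{JEMS}. The last paragraph of the proof therefore applies to it with $\ell=\varepsilon/x_{n+1}$, and gives
\[
\max_{\overline\Omega}\kmax\le C\Big(1+\max_{\partial\Omega}\kmax\Big)
\]
with $C$ independent of $\varepsilon$. This is the form of the estimates in \cite{Wang,MY}. Our constant depends on $\Omega$ while theirs does not, which makes no difference to Theorem \ref{main}.
\end{remark}

\section{The passage to the limit}\label{limit}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u^\varepsilon$ be the solutions in Theorem \ref{GS}. Below, $C$ denotes constants independent of $\varepsilon$. By Theorem \ref{curvature} and \eqref{kappa}, the principal curvatures over $\{d\ge\varepsilon\}$ lie in the set
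\[
\{\kappa\in\Gamma:f(\kappa)=\sigma,\ |\kappa|\le C\},
\]
which is a compact subset of $\Gamma$ by \eqref{f2}. By \eqref{matrix}, \eqref{slope} and \eqref{height}, we also have $|D^2u^\varepsilon|\le C/d$ there. Thus on each compact subset of $\Omega$, for small $\varepsilon$, the functions $u^\varepsilon$ are bounded in $C^2$ and bounded away from zero, and the concave equation $F(A[u^\varepsilon])=\sigma$ is uniformly elliptic. The interior Evans--Krylov and Schauder estimates \cite[Chapters 6 and 17]{GT} bound all higher derivatives locally. Along a sequence $\varepsilon\to0$, the $u^\varepsilon$ therefore converge in $C^\infty_{\mathrm{loc}}(\Omega)$ to an admissible solution $u$ of $F(A[u])=\sigma$. Its principal curvatures are bounded, and
\begin{equation}\label{limitbounds}
c\,d\le u\le\tau d,\qquad|D^2u|\le C/d\qquad\text{in }\Omega .
\end{equation}

In particular $u$ is positive in $\Omega$ and extends continuously by zero to $\partial\Omega$. Its graph $\Sigma$ is a closed embedded submanifold of $\bH^{n+1}$, hence complete, and $\partial_\infty\Sigma=\partial\Omega=\Lambda$.

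It remains to show that $u\in C^1(\overline\Omega)$. Let $\psi=u-\tau d$. Passing to the limit in \eqref{etax} with $R=r$, and using \eqref{limitbounds}, we find
\[
0\ge\psi\ge-\frac{\tau(d^2+u^2)}{2r}\ge-Cd^2,\qquad|D^2\psi|\le\frac Cd\qquad\text{on }\{0<d\le r\}.
\]
Let $x\in\Omega$ with $d(x)\le\min\{r/2,1/4\}$, and put $s=d(x)^{3/2}\le d(x)/2$. Taylor's formula on the ball $B_s(x)$ gives
\[
|D\psi(x)|\le\frac2s\sup_{B_s(x)}|\psi|+s\sup_{B_s(x)}|D^2\psi|\le C\sqrt{d(x)} .
\]
Hence $Du=\tau Dd+D\psi$ extends continuously to $\overline\Omega$, and $u\in C^1(\overline\Omega)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Anderson} M. T. Anderson, \emph{Complete minimal varieties in hyperbolic space}, Invent. Math. \textbf{69} (1982), 477--494.

\bibitem{Andrews} B. Andrews, \emph{Contraction of convex hypersurfaces in Euclidean space}, Calc. Var. Partial Differential Equations \textbf{2} (1994), 151--171.

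\bibitem{CNS} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III: Functions of the eigenvalues of the Hessian}, Acta Math. \textbf{155} (1985), 261--301.

\bibitem{Gerhardt} C. Gerhardt, \emph{Closed Weingarten hypersurfaces in Riemannian manifolds}, J. Differential Geom. \textbf{43} (1996), 612--641.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{AJM} B. Guan and J. Spruck, \emph{Hypersurfaces of constant mean curvature in hyperbolic space with prescribed asymptotic boundary at infinity}, Amer. J. Math. \textbf{122} (2000), 1039--1060.

\bibitem{JEMS} B. Guan and J. Spruck, \emph{Hypersurfaces of constant curvature in hyperbolic space II}, J. Eur. Math. Soc. \textbf{12} (2010), 797--817. Statement numbers refer to arXiv:0810.1781.

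\bibitem{SGAR} B. Guan and J. Spruck, \emph{Convex hypersurfaces of constant curvature in hyperbolic space}, Surveys in Geometric Analysis and Relativity, International Press, 2011.

\bibitem{JGA} B. Guan, J. Spruck and M. Szapiel, \emph{Hypersurfaces of constant curvature in hyperbolic space I}, J. Geom. Anal. \textbf{19} (2009), 772--795.

\bibitem{JDG} B. Guan, J. Spruck and L. Xiao, \emph{Interior curvature estimates and the asymptotic Plateau problem in hyperbolic space}, J. Differential Geom. \textbf{96} (2014), 201--222.

\bibitem{Lu} S. Lu, \emph{On the asymptotic Plateau problem in hyperbolic space}, Proc. Amer. Math. Soc. \textbf{151} (2023).

\bibitem{MY} X. Mei and J. Yan, \emph{The asymptotic Plateau problem for hypersurfaces of constant $H_k$ curvature in hyperbolic space}, arXiv:2609.01104.

\bibitem{NS} B. Nelli and J. Spruck, \emph{On the existence and uniqueness of constant mean curvature hypersurfaces in hyperbolic space}, Geometric Analysis and the Calculus of Variations, International Press, 1996, 253--266.

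\bibitem{RS} H. Rosenberg and J. Spruck, \emph{On the existence of convex hypersurfaces of constant Gauss curvature in hyperbolic space}, J. Differential Geom. \textbf{40} (1994), 379--409.

\bibitem{SUW} W. Sheng, J. Urbas and X.-J. Wang, \emph{Interior curvature bounds for a class of curvature equations}, Duke Math. J. \textbf{123} (2004), 235--264.

\bibitem{ShiSui} S. Shi and Z. Sui, \emph{The asymptotic Plateau problem for $p$-convex hypersurfaces in hyperbolic space}, arXiv:2609.34751.

\bibitem{SuiSun} Z. Sui and W. Sun, \emph{Smooth solutions to asymptotic Plateau type problem in hyperbolic space}, arXiv:2104.09751.

\bibitem{Wang-I} B. Wang, \emph{Curvature estimates for hypersurfaces of constant curvature in hyperbolic space}, arXiv:2205.13739.

\bibitem{Wang-II} B. Wang, \emph{Curvature estimates for hypersurfaces of constant curvature in hyperbolic space II}, arXiv:2505.00760.

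\bibitem{Wang} B. Wang, \emph{Hypersurfaces of constant higher order mean curvature in hyperbolic space with prescribed asymptotic boundary at infinity}, arXiv:2609.01565.

\bibitem{Xiao} L. Xiao, \emph{Curvature flow of complete hypersurfaces in hyperbolic space}, Geom. Dedicata \textbf{164} (2013), 357--383.

\bibitem{Yan} J. Yan, \emph{Global curvature estimates for $\sigma_k$ curvature equations with $k\ge n/2$}, arXiv:2608.25665.

\end{thebibliography}

\end{document}
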